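# Azimuthal instabilities on rotating extremal horizons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the azimuthal instability found by Gajic on extremal Kerr occurs on every rotating degenerate Killing horizon with compact cross-sections in a Ricci-flat spacetime, in any dimension. For generic smooth solutions of the wave equation, the $n$-th transversal derivative reaches size $\tau^{n-1/2}$ along the horizon, the non-degenerate energy does not decay, and local decay outside the horizon is no faster than $\tau^{-1}$. We assume nothing about the exterior beyond a well-posed stationary evolution. In particular, we need no axisymmetry, separability, mode stability or integrability of solutions. The results extend to a cosmological constant and to Kerr–Newman whenever the AdS₂-symmetric near-horizon geometry has an ergoregion.

## 1. Introduction

A black hole is extremal when the Killing field $K$ that generates its event horizon $\mathcal H^+$ has zero surface gravity. Such a horizon has no red-shift to damp waves, and the effects are already visible for
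$$\Box_g\phi=0.\tag{1.1}$$
Aretakis [Are11, Are15] showed that conservation laws on $\mathcal H^+$ force *second* transversal derivatives of decaying solutions to grow. These laws exist on general extremal horizons [LR12].

Gajic [Gaj23] proved that extremal Kerr has a stronger, non-axisymmetric instability, in which *first* derivatives grow like $\tau^{1/2}$. No conservation law lies behind it. He deduces it from global late-time asymptotics, which use Carter's separation, mode stability [TdC20] and an a priori integrability assumption. Without that assumption, his result is a trichotomy: either this instability occurs, or one of two spacetime integrals of the solution diverges.

Here we show that **the azimuthal instability is a local property of the horizon, shared by all rotating Ricci-flat extremal black holes, whatever happens in the exterior.**

### 1.1. Main theorems

We first give rough statements; the precise ones are in §4. The function $\tau$ is a time function with $K\tau=1$, and $Y$ is a $K$-invariant vector field transversal to $\mathcal H^+$.

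**Theorem 1.1 (Azimuthal instabilities; rough version).** *Let $\mathcal H^+$ be a rotating degenerate Killing horizon with compact cross-sections in a Ricci-flat spacetime of any dimension. For generic smooth data for (1.1), supported in an arbitrarily thin neighbourhood of $\mathcal H^+$:*

**(a)** *for every $n\ge0$, the size of $Y^n\phi$ on $\mathcal H^+$ is at least $c\,\tau^{n-1/2}$ along a sequence of times tending to infinity;*

**(b)** *the non-degenerate energy near $\mathcal H^+$ does not tend to zero.*

*The exceptional data have infinite codimension.*

**Theorem 1.2 (Slow tails and energy growth; rough version).** *In the same setting:*

**(c)** *generically, the local $L^2$ norm of $\phi$ is not $o(\tau^{-1})$, even with a weight that vanishes to arbitrarily high order at $\mathcal H^+$;*

**(d)** *the non-degenerate energy is not uniformly bounded by its initial value, and the best constant up to time $T$ is not $o(\log T)$.*

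**Remark 1.1.** The theorems apply to extremal Kerr, to extremal Myers–Perry black holes in all dimensions and to extremal vacuum black rings. On Kerr they hold for each azimuthal number $|m|\ge2$ (Corollary 4.4). So the first alternative in Gajic's trichotomy [Gaj23, Theorem 1.1] always occurs, whether or not the other two do.

**Remark 1.2.** The field equations enter only through the near-horizon geometry. What we use is its AdS₂ symmetry, together with the fact that $K$ is spacelike somewhere in it. This covers extremal Kerr–de Sitter black holes, Kerr–anti-de Sitter with well-posed stationary boundary conditions, and Kerr–Newman with $|a|>M/2$. A mass term is also allowed. Some such condition is needed, since first derivatives stay bounded on extremal Reissner–Nordström [Are11].

**Remark 1.3.** We prove lower bounds only. They hold for time averages along a sequence of times. On Kerr, under his integrability assumption, Gajic obtains exact asymptotics, which we do not. His asymptotics have the rates $\tau^{-1/2}$ on the horizon and $\tau^{-1}$ outside it, matching (a) and (c).

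### 1.2. Previous work

**Extremal black holes.** The closest result is [Gaj23]. We compare with the rate $\tau^{1/2}$ for one derivative stated in its Theorem 1.1 and derived in its §12. We read the exponent $\frac12+k$ printed for $Y^k$ in its Theorem 4.2 as a shift of index.

Gajic has since proved unconditional tails and instabilities for charged fields on extremal Reissner–Nordström [Gaj26]. That paper still records the Kerr theorem as conditional. Fang, Giorgi and Wan [FGW26] prove boundedness, decay and the Aretakis instability without symmetry on extremal Kerr–Newman with $|a|\ll M$. Their range of horizon weights closes at $|a|=M/2$, which is where our hypothesis begins to hold. All of these results rest on global estimates for explicit metrics.

**Near-horizon geometries.** Dunajski and Lucietti [DL23] proved that rotating vacuum near-horizon geometries have enhanced symmetry, with no symmetry assumed. We use their theorem. See [CDKL24] for positive cosmological constant, [Col25] for matter, and [KL13] for examples. Hollands and Ishibashi [HI15], following [DR11], transferred a different, axisymmetric gravitational instability from the near-horizon geometry to the black hole.

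**Heuristics.** The modes responsible for the instability appear in [BH99]. The rates were predicted for Kerr by Casals, Gralla and Zimmerman [CGZ16], and for general extremal black holes by Gralla and Zimmerman [GZ18]; see also [GS26]. Theorems 4.1 and 4.2 prove these scalar predictions, as lower bounds, for the modes they cover.

**Methods.** Using approximate solutions to obstruct decay is classical [Ral69, HS14, Sbi15]. The two-scale function spaces in §6 follow ideas from low-frequency and near-extremal resolvent analysis [Hin22, Hin25].

### 1.3. The main difficulties compared to the Kerr setting

**No upper bounds.** A general exterior may have stable trapping or growing modes, so we cannot first derive tails and then read off the instability. We work instead with approximate solutions supported near $\mathcal H^+$.

**No separation of variables.** The symmetries of the near-horizon geometry need not extend to the spacetime, so corrections to the model couple all angular modes. The stationary operator is not elliptic, because $K$ is spacelike in places, and its indicial roots can accumulate on any line. We must invert the model with only polynomial losses in the angular frequency.

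### 1.4. Remaining questions

Our data are allowed to be non-zero on $\mathcal H^+$. We do not know whether data supported away from the horizon suffice in this generality. We also leave open lower bounds at all late times, linearized gravity, and the Nariai-type and ultracold horizons that exist for positive cosmological constant.

### 1.5. Outline of the remainder of the paper

Sections 2 and 3 set up the geometry and the equation. Section 4 states the theorems and §5 sketches their proofs. We invert the model operator in §6, construct quasimodes in §7, and prove the theorems in §8.

## 2. Preliminaries: geometry and foliations

### 2.1. The spacetime metric

Let $S$ be a compact, connected, orientable manifold without boundary, with points $p$. We work in the collar
$$\mathcal N=\mathbb R_\tau\times[0,2)_x\times S,\qquad \mathcal H^+=\{x=0\},\qquad \mathcal R=\mathcal N\cap\{\tau\ge0\}.$$
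The level sets of $\tau$ are denoted by $\Sigma_\tau$, and $S_\tau=\Sigma_\tau\cap\mathcal H^+$. Put $\Phi_\epsilon(\tau,x,p)=(\tau/\epsilon,\epsilon x,p)$.

**Assumption 1.** The Lorentzian metric $g$ is smooth on $\mathcal N$, the field $K=\partial_\tau$ is Killing, and the $\Sigma_\tau$ are spacelike. As $\epsilon\to0$, $\Phi_\epsilon^*g$ converges to
$$g_0=\Gamma(-x^2d\tau^2+2\,d\tau\,dx)+\gamma+2x\,k^\flat d\tau+x^2|k|^2d\tau^2.\tag{2.1}$$
Here $\gamma$ is a Riemannian metric on $S$, $k$ is a Killing field of $\gamma$, and $\Gamma$ is a positive function on $S$ with $k\Gamma=0$.

The assumption is preserved by $\Phi_\epsilon$, so the collar may be taken as thin as we like. The symbols $\nabla$, $\Delta$ and $\operatorname{div}$ refer to $\gamma$, and $L^2$ norms use $d\gamma$ or $d\gamma\,dx$.

Set $\eta=|k|^2/\Gamma$. Then $g(K,K)=\Gamma(\eta-1)x^2+O(x^3)$. The *ergoregion condition* is
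$$\max_S\eta>1.\tag{2.2}$$
Extremal Kerr–Newman satisfies Assumption 1 with $\eta=4a^2M^2\sin^2\theta/(M^2+a^2\cos^2\theta)^2$. For this family, (2.2) means $|a|>M/2$.

### 2.2. Vacuum horizons

In Gaussian null coordinates, the near-horizon limit of a degenerate Killing horizon is $r^2F\,dv^2+2\,dv\,dr+2rX^\flat dv+\gamma$. The horizon is *rotating* if $X$ is not a gradient. In a Ricci-flat spacetime, a non-rotating horizon has Ricci-flat cross-sections [CRT06].

**Theorem A** ([DL23, Theorem 1.1 and §2.3]; [CDKL24] for $\Lambda>0$). *Suppose that $\operatorname{Ric}(g)=\Lambda g$ and that the horizon is rotating, with compact cross-section. Then there is a function $\Gamma>0$ such that $k=\Gamma X+\nabla\Gamma$ is a non-zero Killing field of $\gamma$, $k\Gamma=0$, and $A=\Gamma F-|k|^2/\Gamma$ is constant. If $\Lambda\le0$, then $A<0$. Moreover,*
$$\operatorname{Ric}(\gamma)=\frac{k^\flat\otimes k^\flat-d\Gamma\otimes d\Gamma}{2\Gamma^2}+\frac{\nabla^2\Gamma}{\Gamma}+\Lambda\gamma,\qquad \Delta\Gamma=2A+\frac{|k|^2}{\Gamma}-2\Lambda\Gamma.\tag{2.3}$$

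If $A<0$, multiply $\Gamma$ by a constant so that $A=-1$. Put $x=r/\Gamma$ and $\tau=v-\vartheta(x,p)$, where $\vartheta$ is any smooth function that makes the level sets of $\tau$ spacelike. Then Assumption 1 holds, after rescaling by some $\Phi_\epsilon$.

**Lemma 2.1.** *In the setting of Theorem A with $A=-1$, either (2.2) holds, or $\eta\equiv1$ and $\Lambda<0$. In particular, (2.2) holds if $\Lambda\ge0$ or if $S$ has non-zero Euler characteristic.*

*Proof.* We work where $k\ne0$. Since $\nabla k$ is antisymmetric and $\nabla_kk=-\frac12\nabla|k|^2$,
$$|\nabla k|^2\ge\frac{|\nabla|k|^2|^2}{2|k|^2},\qquad \nabla^2\Gamma(k,k)=\tfrac12\nabla|k|^2\cdot\nabla\Gamma.$$
Insert these and (2.3) into Bochner's formula $\frac12\Delta|k|^2=|\nabla k|^2-\operatorname{Ric}(k,k)$, and multiply by $2/\eta$. This gives
$$\operatorname{div}(\Gamma\nabla\log|k|^2)\ge-\eta-2\Lambda\Gamma.$$
Subtracting $\Delta\Gamma=\eta-2-2\Lambda\Gamma$, we obtain
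$$\operatorname{div}(\Gamma\nabla\log\eta)\ge2(1-\eta).$$
Suppose $\eta\le1$. By the strong maximum principle, the set where $\eta$ is maximal is open. Hence $\eta$ is constant, and the inequality forces $\eta\equiv1$. Then $k$ has no zeros, and integrating $\Delta\Gamma=-1-2\Lambda\Gamma$ gives $\Lambda<0$. ∎

The exceptional case occurs for the extremal BTZ black hole.

## 3. Preliminaries: wave equation

### 3.1. The wave operator

Fix $\mathfrak m\in\mathbb R$. We consider complex-valued solutions of
$$P\phi=0,\qquad P=\Gamma(\Box_g-\mathfrak m).\tag{3.1}$$
The metric $g_0$ has volume density $\Gamma\sqrt{\det\gamma}$ and inverse $\Gamma^{-1}\big(2\partial_x\cdot(\partial_\tau-xk)+x^2\partial_x^2\big)+\gamma^{-1}$. The corresponding operator is therefore
$$P_0=2\partial_\tau\partial_x+\partial_xx^2\partial_x-(2x\partial_x+1)k-\mathsf M,\qquad \mathsf M=-\operatorname{div}(\Gamma\nabla\,\cdot\,)+\mathfrak m\Gamma.\tag{3.2}$$

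**Lemma 3.1.** *The difference $P-P_0$ is a finite sum of terms $x^{\max(0,\,l-i+1)}c(x,p)\,\partial_\tau^i\partial_x^lD$, where $c$ is smooth and $D$ is a differential operator on $S$.*

*Proof.* By Taylor's theorem and Assumption 1, $\Phi_\epsilon^*g$ is smooth in $\epsilon$ up to $\epsilon=0$. Hence the coefficients of $\Phi_\epsilon^*(P-P_0)$ tend to zero. In local coordinates, pullback replaces the coefficient $c(x,p)$ of a term containing $\partial_\tau^i\partial_x^l$ by $\epsilon^{i-l}c(\epsilon x,p)$. This tends to zero only if $c$ vanishes to the stated order. ∎

For real $\sigma$, we write $P(\sigma)$ and $P_0(\sigma)$ for the operators obtained by replacing $\partial_\tau$ with $\sigma$.

### 3.2. The initial value problem

Let $\mathcal D$ be the Fréchet space of pairs of smooth functions on $\Sigma_0$ that vanish for $x\ge1$. Equation (3.1) expresses $K^2\phi$ in terms of spatial derivatives of $(\phi,K\phi)$. It thus defines a differential operator $\mathcal A:\mathcal D\to\mathcal D$ of order two, which sends $(\phi,K\phi)$ to $(K\phi,K^2\phi)$. Directly from this definition,
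$$(\sigma-\mathcal A)(u,\sigma u)=\big(0,\ (\Gamma g^{\tau\tau})^{-1}P(\sigma)u\big).\tag{3.3}$$

**Assumption 2.** There is a continuous linear map $\mathcal D\to C^\infty(\mathcal R)$, $\mathbf u\mapsto\phi_{\mathbf u}$, such that $\phi_{\mathbf u}$ solves (3.1) with data $(\phi,K\phi)|_{\Sigma_0}=\mathbf u$, and $K\phi_{\mathbf u}=\phi_{\mathcal A\mathbf u}$.

Every well-posed $K$-invariant evolution has this property. For example, suppose $\mathcal R$ lies in the future domain of dependence of a spacelike hypersurface extending $\Sigma_0$, and $K$ is Killing on that domain. Then $K\phi_{\mathbf u}$ and $\phi_{\mathcal A\mathbf u}$ have the same data, so they agree. This is the situation in the usual black hole exteriors. Assumption 2 contains no bound on growth in time.

### 3.3. Angular modes

The elliptic self-adjoint operator $\mathsf M$ commutes with the skew-adjoint operator $k$. Choose an orthonormal basis $(Z_j)$ of $L^2(S)$ with $\mathsf MZ_j=\mu_jZ_j$ and $kZ_j=iq_jZ_j$. Define
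$$\nu_j=\sqrt{\tfrac14+\mu_j-q_j^2}\in[0,\infty)\cup i(0,\infty),\qquad h_j=\tfrac12+\operatorname{Re}\nu_j.$$
We call $j$ *principal* if $\nu_j^2<0$. Since $|kZ|^2\le\eta\,\Gamma|\nabla Z|^2$, there is $C_0\ge1$ such that, for all $j$,
$$\mu_j+C_0\ge1,\qquad q_j^2\le C_0(\mu_j+C_0).\tag{3.4}$$

**Lemma 3.2.** *If (2.2) holds, there are infinitely many principal indices.*

*Proof.* For smooth $Z$,
$$\sum_j(\mu_j-q_j^2)|\langle Z,Z_j\rangle|^2=\int_S\Gamma|\nabla Z|^2-|kZ|^2+\mathfrak m\Gamma|Z|^2.$$
Choose a real function $\psi$ with $d\psi=k^\flat$ at a point where $\eta>1$. Near that point, $\Gamma|\nabla\psi|^2-(k\psi)^2<0$. Take $Z=\chi e^{iL\psi}$ with $\chi$ supported there. The right side tends to $-\infty$ as $L\to\infty$, while $\|Z\|_{L^2}$ stays fixed. Hence $\inf_j(\mu_j-q_j^2)=-\infty$. ∎

### 3.4. Solutions of the model equation

Fix $j$ and drop it from the notation. For $\sigma>0$, put $y=x/\sigma$. Then $P_0(\pm\sigma)$ acts on the coefficient of $Z_j$ as
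$$L_\pm u=(y^2u')'\pm2u'-iq(2yu'+u)-\mu u.$$
Let $t=\log y$, and let a dot denote $\partial_t$. The substitution
$$u=e^{\pm1/y}y^{iq-1/2}\omega,\qquad H=e^{\mp1/y}y^{1/2-iq}f\tag{3.5}$$
turns $L_\pm u=f$ into
$$\ddot\omega-U_\pm\omega=H,\qquad U_\pm=\nu^2+y^{-2}\mp2iqy^{-1}.\tag{3.6}$$
Set $\beta_n=(n+\frac12-iq)^2-\nu^2$.

**Lemma 3.3.**

(i) *For $f\in C^\infty([0,b])$, the equation $L_+u=f$ has a smooth solution on $[0,b]$ with any prescribed value $u(0)$. Every smooth solution satisfies*
$$|u^{(n+1)}(y)|\le\tfrac12\sup_{[0,y]}\big(|f^{(n)}|+|\beta_n||u^{(n)}|\big).\tag{3.7}$$

(ii) *Let $W$ be the smooth solution of $L_+W=0$ with $W(0)=1$, and put $\omega_0=e^{-1/y}y^{1/2-iq}W$. The solutions of (3.6) with $H=0$ that are square integrable near $t=-\infty$ are the multiples of $\omega_0$ for the sign $+$, and of $\overline{\omega_0}$ for the sign $-$.*

(iii) *If $\nu\neq0$, then $|((1+y)\partial_y)^nW|\le C_n(1+y)^{h-1}$ for all $n$. If $j$ is principal or $q\ne0$, then $W^{(n)}(0)\ne0$ for all $n$.*

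(iv) *If $j$ is principal, then $\omega_0=c_+y^{\nu}+c_-y^{-\nu}+O(y^{-1})$ as $y\to\infty$, with $c_+c_-\ne0$. This expansion may be differentiated in $t$.*

*Proof.* Differentiating $L_+u=f$ exactly $n$ times gives
$$y^2u^{(n+2)}+2\big(1+(n+1-iq)y\big)u^{(n+1)}=f^{(n)}-\beta_nu^{(n)}.\tag{3.8}$$
Regard this as a first-order equation for $u^{(n+1)}$ with right side $G$. Its only bounded solution is
$$\mathcal T_nG(y)=\int_0^\infty e^{-2r}(1+ry)^{2iq-2n-2}\,G\Big(\frac y{1+ry}\Big)\,dr.$$
This proves (3.7). The operator $\mathcal T_0$ preserves each space $C^l([0,b])$. So the Volterra equation $u=u(0)+\int_0^y\mathcal T_0(f-\beta_0u)$ can be solved by iteration, and its solution is smooth. This proves (i).

With $H=0$ and $z=2/y$, the function $y^{-1/2}\omega$ solves Whittaker's equation in $z$ with parameters $(\pm iq,\nu)$; see [DLMF, §13.14]. As $z\to\infty$, one solution decays like $e^{-z/2}$ and the others grow like $e^{z/2}$, up to powers of $z$. Together with $U_-=\overline{U_+}$, this proves (ii).

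The point $z=0$ is regular singular with exponents $\frac12\pm\nu$, which gives the bound in (iii). Evaluating (3.8) at $y=0$ gives $2W^{(n+1)}(0)=-\beta_nW^{(n)}(0)$. The factors $n+\frac12-iq\pm\nu$ of $\beta_n$ are non-zero if $\nu$ is imaginary, and also if $\nu$ is real and $q\ne0$.

Finally, (iv) is the connection formula [DLMF, 13.14.33]. Up to non-zero factors, $c_\pm$ is the value of Euler's Gamma function at $\pm2\nu$ divided by its value at $\frac12\pm\nu-iq$. None of these points is a pole when $\nu\in i(0,\infty)$. ∎

## 4. Precise statements of the main theorems

Assumptions 1 and 2 are in force from now on. Let $Y$ be a smooth real vector field that commutes with $K$ and is transversal to $\mathcal H^+$. Put $\Sigma_\tau'=\Sigma_\tau\cap\{x\le1\}$.

For a continuous function $\varphi\ge0$, we write $\varphi\succcurlyeq\tau^s$ if
$$\limsup_{T\to\infty}\frac1T\int_0^T(1+\tau)^{-s}\varphi(\tau)\,d\tau>0.$$
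This implies that $\varphi(\tau_i)\ge c\,\tau_i^s$ for some $c>0$ and some sequence $\tau_i\to\infty$.

**Theorem 4.1.** *Assume (2.2). For each of the following statements about $\phi=\phi_{\mathbf u}$, the data for which it fails form a meagre linear subspace of $\mathcal D$ of infinite codimension:*
$$\begin{aligned}
&\text{(a)}\quad \|Y^n\phi\|_{L^2(S_\tau)}\succcurlyeq\tau^{n-1/2} &&(n\ge0),\\
&\text{(b)}\quad \|Y^n\phi\|_{L^2(\Sigma'_\tau)}\succcurlyeq\tau^{n-1} &&(n\ge1),\\
&\text{(c)}\quad \|x^n\phi\|_{L^2(\Sigma'_\tau)}\succcurlyeq\tau^{-1} &&(n\ge0).
\end{aligned}$$
*In particular, all of them hold simultaneously for a residual set of data.*

Because the codimension is infinite, the instability persists when finitely many Aretakis charges are required to vanish.

The next theorem localizes the growth to a single mode or a single generator. It does not need (2.2).

**Theorem 4.2.** *Suppose that $j$ is principal, or that $\nu_j\ne0$ and $q_j\ne0$. Let $n>h_j-1$, and let $p\in S$ satisfy $Z_j(p)\ne0$. For all data outside a meagre subset of $\mathcal D$,*
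$$|\langle Y^n\phi|_{S_\tau},Z_j\rangle|\succcurlyeq\tau^{n-h_j}\qquad\text{and}\qquad|Y^n\phi(\tau,0,p)|\succcurlyeq\tau^{n-h_j}.$$

Define the local non-degenerate energy
$$E[\phi](\tau)=\int_{\Sigma'_\tau}|K\phi|^2+|\partial_x\phi|^2+|\nabla\phi|^2+|\phi|^2.$$
Let $\mathcal C(T)\in[1,\infty]$ be the least constant such that $E[\phi_{\mathbf u}](\tau)\le\mathcal C(T)E[\phi_{\mathbf u}](0)$ for all $\mathbf u\in\mathcal D$ and $0\le\tau\le T$.

**Theorem 4.3.** *If (2.2) holds, then $\limsup_{T\to\infty}\mathcal C(T)/\log T>0$.*

Theorems 1.1 and 1.2 follow from Theorems 4.1 and 4.3, together with Theorem A and Lemma 2.1.

**Corollary 4.4.** *On extremal Kerr with $\mathfrak m=0$, let $|m|\ge2$, and let $\mathcal D_m\subset\mathcal D$ consist of the data with azimuthal number $m$. Then (a)–(c) hold for a residual subset of $\mathcal D_m$. Theorem 4.3 also holds with $\mathcal D_m$ in place of $\mathcal D$.*

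## 5. A sketch of the proofs

**Part I: Quasimodes.** For a principal mode and small $\sigma>0$, the function $e^{\sigma\tau}\sigma^{-1/2}W(x/\sigma)Z_j$ solves the near-horizon equation. Its spatial part has size $\sigma^{-1/2}$ on the horizon but is bounded at $x\sim1$. Cutting it off at $x\sim1$ therefore costs only a bounded error. We correct it until the error for the true operator is bounded in $C^N$, for any given $N$.

**Part II: From quasimodes to solutions.** By Duhamel's formula, the quasimode is the Laplace transform of the solution whose data are this error. So bounded data produce a Laplace transform of size $\sigma^{-1/2}$ on the horizon. By the uniform boundedness principle, this is incompatible with $o(\tau^{-1/2})$ decay for all data.

**Part III: The exterior.** We pair the solution with a second quasimode, which decays in time and vanishes to infinite order at $\mathcal H^+$. The pairing initially has size $\sigma^{-1}$, and it can change only through the values of the solution outside the horizon. This gives (c).

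## 6. Frequency-space analysis

### 6.1. Function spaces

Let $0<\sigma\le1$ and $\rho=x+\sigma=\sigma(1+y)$. Consider families $u=(u_\sigma)$ of smooth functions on $[0,1]\times S$. We say that $u\in\mathcal X_+^a$ if
$$|(\rho\partial_x)^n\nabla^lu_\sigma|\le C_{n,l}\,\rho^a\quad\text{for all }n,l,$$
with constants independent of $\sigma$. We say that $u\in\mathcal X_-^a$ if $(\rho/x)^Ne^{\sigma/x}u\in\mathcal X_+^a$ for every $N$. No regularity in $\sigma$ is required.

Both classes shrink as $a$ increases. They are preserved by $\rho\partial_x$ and by differential operators on $S$. They are also preserved by multiplication by $x/\rho$, by $\sigma/\rho$ and by smooth functions. Lemma 3.1 therefore gives
$$P(\pm\sigma)-P_0(\pm\sigma):\ \mathcal X_\pm^a\to\mathcal X_\pm^{a+1}.\tag{6.1}$$
The main estimate says that inverting the model loses only half of this gain.

**Proposition 6.1.** *Let $a\ge\frac12$ and $f\in\mathcal X_\pm^a$. There is $u\in\mathcal X_\pm^{a-1/2}$ with $P_0(\pm\sigma)u=f$.*

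Expand $f=\sum f_jZ_j$, and put $\lambda_j=2+|\mu_j|+|q_j|$. Integration by parts with $\mathsf M$, together with (3.4), shows that each seminorm of $f_j$ is $O(\lambda_j^{-l})$ for every $l$. By elliptic regularity and Weyl's law, $\|Z_j\|_{C^l}$ and $j$ are bounded by powers of $\lambda_j$.

It is therefore enough to solve $L_\pm u_j=f_j$ on $0\le y\le1/\sigma$, linearly in $f_j$, with polynomial bounds. This means that each seminorm of $u_j$ is at most $C\lambda_j^C$ times finitely many seminorms of $f_j$.

For the rest of this section we drop $j$ and normalize those seminorms of $f$ to be at most one. We write $\lesssim$ for an inequality up to a factor $C\lambda^C$, with $C$ independent of $j$ and $\sigma$. Note that $|\nu^2|\le\lambda^2$. For both signs, the function $H$ in (3.5) satisfies
$$|H|\le y^{1/2}\rho^a.\tag{6.2}$$

### 6.2. Uniform estimates for the radial equation

For $b\ge1$, let $\mathcal V_b$ be the space of $\omega\in H^1((-\infty,\log b)_t)$ with $y^{-1}\omega\in L^2$. It embeds compactly in $L^2(dt)$ and in $L^2(y^{-1}dt)$. Hence the Fredholm alternative applies to (3.6) in $\mathcal V_b$, with a Dirichlet or Neumann condition at $y=b$. Integrals and norms in the next proof use $dt$.

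**Lemma 6.2.** *If (6.2) holds, then (3.6) has a solution $\omega\in\mathcal V_{1/\sigma}$, depending linearly on $H$, with*
$$|\omega|\lesssim(1+y)^{1/2}\rho^{a-1/2}.\tag{6.3}$$

*Proof.* **Case 1: $\nu^2\ge(a+\frac14)^2$.** Impose the Dirichlet condition at $y=1/\sigma$. Let $\varpi=(1+y)^{-a}$, so that $|\dot\varpi|\le a\varpi$. Test (3.6) against $\varpi^2\overline\omega$ and take the real part:
$$\int|\partial_t(\varpi\omega)|^2+(\nu^2-a^2)|\varpi\omega|^2\le\|\varpi H\|\,\|\varpi\omega\|.$$
Since $\nu^2-a^2\ge\frac14$, this proves uniqueness and hence existence. By (6.2), $\|\varpi H\|^2\le\sigma^{2a-1}$. The Sobolev inequality then gives $|\omega|\le C\sigma^{a-1/2}(1+y)^a$, which is (6.3).

**Case 2: $\nu^2<(a+\frac14)^2$ and $|q|\ge1$.** Impose the Dirichlet condition at $b=\min(\lambda,1/\sigma)$. On $y\le b$ we have
$$\int|\dot\omega|^2+U_\pm|\omega|^2=-\int H\overline\omega.$$
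The imaginary part of $U_\pm$ has a fixed sign, so
$$2|q|\int y^{-1}|\omega|^2\le\|y^{1/2}H\|\,\|y^{-1/2}\omega\|.$$
This proves uniqueness and existence. Since $b\le\lambda$, it also gives $\|\omega\|\lesssim\sigma^a$. The real part gives $\|\dot\omega\|^2\le\lambda^2\|\omega\|^2+\|H\|\|\omega\|$. Thus $|\omega|\lesssim\sigma^a$ for $y\le b$. Using the equation on the last unit $t$-interval, we also get $|\dot\omega|\lesssim\sigma^a$ at $y=b$.

If $b<1/\sigma$, continue $\omega$ by solving the initial value problem from $y=b=\lambda$. We treat $U_\pm-\nu^2$ as a perturbation, which satisfies
$$\int_{\log\lambda}^\infty|U_\pm-\nu^2|\,dt\le3.$$
Because $0\le\operatorname{Re}\nu<a+\frac14$, the unperturbed propagators satisfy
$$|\cosh\nu s|+|\nu^{-1}\sinh\nu s|\le Ce^{(a+3/8)s}\qquad(s\ge0),$$
uniformly in $\nu$. Also $|H|\le C\sigma^ae^{(a+1/2)t}$. Variation of constants and Grönwall's inequality, applied to $e^{-(a+1/2)t}|\omega|$, give $|\omega|\lesssim\sigma^ay^{a+1/2}$. This implies (6.3), since $\rho\le2$.

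**Case 3: $\nu^2<(a+\frac14)^2$ and $|q|<1$.** Here $\mu$ is bounded, so only finitely many modes occur and constants may depend on the mode. By Lemma 3.3(ii), the homogeneous solutions in $\mathcal V_1$ form a one-dimensional space. A non-zero one cannot satisfy both the Dirichlet and the Neumann condition at $y=1$. Impose a condition that it fails. The resulting problem is invertible, so $|\omega|\le C\sigma^a$ for $y\le1$ and $|\dot\omega|\le C\sigma^a$ at $y=1$. Continue from $y=1$ as in Case 2. ∎

### 6.3. Proof of Proposition 6.1

Define $u$ by (3.5), with $\omega$ from Lemma 6.2.

**Step 1: away from $y=0$.** On a unit $t$-interval, $\sup|\dot\omega|\le C(\sup|\omega|+\sup|\ddot\omega|)$. Fix $y_1\in(0,1]$. For $y\ge y_1$, every $t$-derivative of $U_\pm$ is $\lesssim1$, and every $t$-derivative of $H$ is $\lesssim y^{1/2}\rho^a$. So (3.6) and its derivatives extend (6.3) to all $\partial_t^n\omega$ in this region. This gives the required bounds on $u$ for $y\ge y_1$, where the two classes coincide.

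**Step 2: the sign $-$, near $y=0$.** For $y\le1$ and any $N$, we have $|\partial_t^nH|\lesssim\sigma^ay^N$. Put $y_*=(\lambda^2+N^2+1)^{-1/2}$. For $y\le y_*$ we have $\operatorname{Re}U_-\ge N^2+1$. Hence, wherever $\omega\ne0$,
$$\partial_t^2|\omega|\ge(N^2+1)|\omega|-|H|.$$
Let
$$B=\sup_{y\le y_*}y^{-N}|H|+y_*^{-N}|\omega(y_*)|\lesssim\sigma^{a-1/2}.$$
The function $|\omega|-By^N$ is non-positive at $y_*$ and tends to zero as $y\to0$. At a positive maximum, its second $t$-derivative would be at least $(N^2+1)(|\omega|-By^N)>0$, which is impossible.

Thus $|\omega|\lesssim\sigma^{a-1/2}y^N$ for $y\le1$ and every $N$. The argument of Step 1 gives the same bound for all derivatives, since each use of (3.6) costs only a fixed power of $y^{-1}$. As $e^{1/y}u=y^{iq-1/2}\omega$, these are the bounds that define $\mathcal X_-^{a-1/2}$.

**Step 3: the sign $+$, near $y=0$.** By Lemma 3.3(i) and (ii), $u$ differs from a smooth solution by a multiple of $W$, so it is smooth at $y=0$. Here (6.3) is too weak because of the factor $e^{1/y}$ in (3.5), and we use an energy estimate for $u$ itself.

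Put $\mu'=\mu+C_0$, $\kappa=C_0+C_0^2$ and $y_1=\kappa^{-1/2}$. Write the equation as
$$(y^2u')'+2u'-2iqyu'-\mu'u=f+(iq-C_0)u.$$
Multiply by $e^{\kappa y}\overline{u'}$ and take the real part:
$$\begin{aligned}
\tfrac12\big[e^{\kappa y}(y^2|u'|^2-\mu'|u|^2)\big]'
&+e^{\kappa y}\Big[\big(2+y-\tfrac\kappa2y^2\big)|u'|^2+\tfrac\kappa2\mu'|u|^2\Big]\\
&\le e^{\kappa y}\Big[|u'|^2+\tfrac12|f|^2+\tfrac12(q^2+C_0^2)|u|^2\Big].
\end{aligned}$$
By (3.4), $q^2+C_0^2\le\kappa\mu'$. Also $1-\frac\kappa2y^2\ge\frac12$ on $[0,y_1]$, and the boundary term at $y=0$ has a favourable sign. Integration therefore gives
$$\int_0^{y_1}|u'|^2dy\le C\int_0^{y_1}|f|^2dy+C\mu'|u(y_1)|^2.$$
With Step 1, this yields $|u|\lesssim\sigma^{a-1/2}$ on $[0,y_1]$. Induction using (3.7) gives the same bound for every $u^{(n)}$. ∎

## 7. Construction of quasimodes

Put $W_j^+=W_j$ and $W_j^-=e^{-2/y}y^{2iq_j}\overline{W_j}$. By (3.5) and Lemma 3.3(ii), $L_\pm W_j^\pm=0$.

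**Proposition 7.1.** *Let $\nu_j\ne0$ and $N\in\mathbb N$. There are families $u_j^\pm\in\mathcal X_\pm^{h_j-1}$, vanishing for $x\ge\frac34$, such that*
$$u_j^\pm-\sigma^{h_j-1}W_j^\pm(x/\sigma)Z_j\in\mathcal X_\pm^{h_j-1/2},\qquad P(\pm\sigma)u_j^\pm\in\mathcal X_\pm^N.\tag{7.1}$$

*Proof.* Let $u^{[0]}=\sigma^{h_j-1}W_j^\pm(x/\sigma)Z_j$. It solves $P_0(\pm\sigma)u^{[0]}=0$, and it lies in $\mathcal X_\pm^{h_j-1}$ by Lemma 3.3(iii). Write $R=P(\pm\sigma)-P_0(\pm\sigma)$.

Suppose $u^{[i]}\in\mathcal X_\pm^{h_j-1+i/2}$. By (6.1), $Ru^{[i]}\in\mathcal X_\pm^{h_j+i/2}$, and $h_j\ge\frac12$. So Proposition 6.1 provides $u^{[i+1]}\in\mathcal X_\pm^{h_j-1+(i+1)/2}$ with $P_0(\pm\sigma)u^{[i+1]}=-Ru^{[i]}$. The sum telescopes:
$$P(\pm\sigma)\sum_{i=0}^{2N}u^{[i]}=Ru^{[2N]}\in\mathcal X_\pm^N.$$
Multiply the sum by a cut-off $\chi(x)$ that equals $1$ for $x\le\frac12$ and $0$ for $x\ge\frac34$. The resulting changes are supported where $\rho\sim1$, so they belong to $\mathcal X_\pm^a$ for every $a$. ∎

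Define data in $\mathcal D$ by
$$\mathbf u_j=(u_j^+,\sigma u_j^+),\qquad \mathbf f_j=(\sigma-\mathcal A)\mathbf u_j.$$
By (3.3) and (7.1),
$$\sup_{0<\sigma\le1}\|\mathbf f_j\|_{C^N}<\infty.\tag{7.2}$$

**Lemma 7.2.** *Let $n>h_j-1$ and $N\ge2n$. As $\sigma\to0$, uniformly for $0\le x\le\sigma$ and $p\in S$,*
$$Y^n\phi_{\mathbf u_j}(0,x,p)=\sigma^{h_j-1-n}\Big[(Yx)^n\,W_j^{(n)}(x/\sigma)Z_j(p)+o(1)\Big].$$

*Proof.* The restriction of $K^i\phi_{\mathbf u_j}$ to $\Sigma_0$ is the first component of
$$\mathcal A^i\mathbf u_j=\sigma^i\mathbf u_j-\sum_{l<i}\sigma^l\mathcal A^{i-1-l}\mathbf f_j.$$
By (7.2), it follows that $Y^n\phi_{\mathbf u_j}=Y^n(e^{\sigma\tau}u_j^+)+O(1)$ on $\Sigma_0$. This error is negligible, because $h_j-1-n<0$.

In $Y^n(e^{\sigma\tau}u_j^+)$, the terms with fewer than $n$ derivatives in $x$ are $O(\sigma^{h_j-n})$. The correction in (7.1) contributes $O(\sigma^{h_j-1/2-n})$. The remaining term is the one displayed. ∎

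## 8. Azimuthal instabilities

### 8.1. Uniform boundedness

Let $\mathcal B$ be a Banach space. An *observable* is a continuous linear map $\Theta:\mathcal D\to C^1([0,\infty);\mathcal B)$ such that $\frac d{d\tau}\Theta\mathbf u=\Theta\mathcal A\mathbf u$. By Assumption 2, each quantity in Theorems 4.1 and 4.2 is the norm of an observable.

Let $\mathbf f=(\sigma-\mathcal A)\mathbf u$. Then $\frac d{d\tau}(e^{-\sigma\tau}\Theta\mathbf u)=-e^{-\sigma\tau}\Theta\mathbf f$. If $e^{-\sigma\tau}\|\Theta\mathbf u\|$ and $e^{-\sigma\tau}\|\Theta\mathbf f\|$ are integrable, the first of them tends to zero along a sequence. Therefore
$$\Theta\mathbf u(\tau)=\int_0^\infty e^{-\sigma\tau'}\,\Theta\mathbf f(\tau+\tau')\,d\tau'.\tag{8.1}$$

Given $s\in\mathbb R$, define
$$M_T(\mathbf u)=\frac1T\int_0^T(1+\tau)^{-s}\|\Theta\mathbf u(\tau)\|\,d\tau,\qquad\mathcal E=\{\mathbf u\in\mathcal D:M_T(\mathbf u)\to0\}.$$
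The subspace $\mathcal E$ consists exactly of the data for which $\|\Theta\mathbf u\|\succcurlyeq\tau^s$ fails. Identity (8.1) applies whenever $\mathbf u,\mathbf f\in\mathcal E$.

**Lemma 8.1.** *Either $\mathcal E=\mathcal D$ or $\mathcal E$ is meagre. If $\mathcal E$ has finite codimension, there is an $N$ with the following property. For each integer $l\ge0$ with $s+l+1>0$,*
$$\int_0^\infty\tau^le^{-\sigma\tau}\|\Theta\mathbf f(\tau)\|\,d\tau=o(\sigma^{-s-l-1})\quad\text{as }\sigma\to0,\tag{8.2}$$
*uniformly over $\mathbf f\in\mathcal E$ with $\|\mathbf f\|_{C^N}\le1$.*

*Proof.* Equip $\mathcal E$ with the seminorms of $\mathcal D$ together with $\sup_{T\ge1}M_T$. This makes it a Fréchet space, continuously included in $\mathcal D$. The first claim is then the open mapping theorem [Rud91, Theorem 2.11].

If the codimension is finite, apply the same theorem to the direct sum of $\mathcal E$ and a finite-dimensional complement. This gives $\sup_{T\ge1}M_T\le C\|\cdot\|_{C^{N-1}}$ on $\mathcal E$ for some $N$. The unit ball of $C^N$ is totally bounded in $C^{N-1}$. Hence
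$$\epsilon_T=\sup\{M_T(\mathbf f):\mathbf f\in\mathcal E,\ \|\mathbf f\|_{C^N}\le1\}$$
is bounded for $T\ge1$ and tends to zero. A dyadic decomposition bounds the integral in (8.2) by
$$C\sum_{i\ge0}2^{i(s+l+1)}e^{-\sigma2^{i-1}}\epsilon_{2^i},$$
which is $o(\sigma^{-s-l-1})$. ∎

### 8.2. Growth on the horizon

*Proof of Theorem 4.2.* Let $\Theta$ be either scalar observable in the statement, and take $s=n-h_j$. By Lemma 8.1, it suffices to rule out $\mathcal E=\mathcal D$.

Suppose $\mathcal E=\mathcal D$. Construct the quasimode with $N\ge2n$ at least as large as in Lemma 8.1. By (8.1), (7.2) and (8.2) with $l=0$,
$$|\Theta\mathbf u_j(0)|=o(\sigma^{h_j-1-n}).$$
On the other hand, $W_j^{(n)}(0)\ne0$ by Lemma 3.3(iii), and $Yx$ has a fixed sign on $S$. So Lemma 7.2 gives $|\Theta\mathbf u_j(0)|\ge c\,\sigma^{h_j-1-n}$, a contradiction. ∎

*Proof of Theorem 4.1(a), (b).* By Lemma 8.1, it suffices to show that $\mathcal E$ has infinite codimension. Suppose its codimension is $d<\infty$. By Lemma 3.2, we can choose a set $J$ of $2d+1$ principal indices. Construct their quasimodes with $N\ge2n$ at least as large as in Lemma 8.1.

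For each $\sigma$ there are coefficients with $\sum_J|c_j|^2=1$ such that
$$\mathbf u=\sum_Jc_j\mathbf u_j\in\mathcal E,\qquad\mathbf f=\sum_Jc_j\mathbf f_j\in\mathcal E,\tag{8.3}$$
because (8.3) imposes only $2d$ linear conditions. By (8.1), (7.2) and (8.2), $\|\Theta\mathbf u(0)\|=o(\sigma^{-s-1})$.

In (a) we have $s=n-\frac12$. Lemma 7.2 and the orthonormality of the $Z_j$ give $\|\Theta\mathbf u(0)\|\ge c\,\sigma^{-n-1/2}$. In (b) we have $s=n-1$. Integrating the same formula over $0\le x\le\sigma$ gives $\|\Theta\mathbf u(0)\|\ge c\,\sigma^{-n}$. Both lower bounds contradict the upper bound. ∎

### 8.3. Slow decay outside the horizon

*Proof of Theorem 4.1(c).* Now $\Theta\mathbf u=x^n\phi_{\mathbf u}|_{\Sigma'_\tau}$ and $s=-1$. Suppose again that $\mathcal E$ has finite codimension, and choose $\mathbf u,\mathbf f$ as in (8.3). Then (8.1), (7.2) and (8.2) with $l=1$ give
$$\int_0^\infty e^{-\sigma\tau}\|\Theta\mathbf u\|\,d\tau\le\int_0^\infty\tau e^{-\sigma\tau}\|\Theta\mathbf f\|\,d\tau=o(\sigma^{-1}).\tag{8.4}$$

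Let $j\in J$ maximize $|c_j|$, so that $|c_j|\ge|J|^{-1/2}$. Put $\phi=\phi_{\mathbf u}$ and $\psi=e^{-\sigma\tau}\overline{u_j^-}$. Since $P$ has real coefficients and $N\ge n$, (7.1) gives
$$|P\psi|\le Ce^{-\sigma\tau}x^n,$$
with $C$ independent of $\sigma$. Consider the pairing
$$Q(\tau)=\int_{\Sigma_\tau}g^{\tau\alpha}(\psi\,\partial_\alpha\phi-\phi\,\partial_\alpha\psi)\sqrt{|\det g|}\,dx\,dp.$$
The function $\psi$ vanishes to infinite order at $x=0$ and vanishes for $x\ge\frac34$. Green's identity therefore has no boundary terms, and
$$|Q'(\tau)|\le Ce^{-\sigma\tau}\|\Theta\mathbf u(\tau)\|.$$
Moving the spatial derivatives off $\phi$ in the definition of $Q$ shows that
$$|Q|\le C_\sigma e^{-\sigma\tau}\big(\|\Theta\mathbf u\|+\|\Theta\mathcal A\mathbf u\|\big).$$
The right side is integrable, because $\mathcal A\mathbf u=\sigma\mathbf u-\mathbf f\in\mathcal E$. So $Q$ tends to zero along a sequence, and (8.4) implies
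$$Q(0)=o(\sigma^{-1}).\tag{8.5}$$

We now compute $Q(0)$. By Assumption 1, $g^{\tau x}\sqrt{|\det g|}=\sqrt{\det\gamma}\,(1+O(x))$. Insert (7.1), with $h=\frac12$. All terms other than the leading radial one are $O(\rho^{-3/2})$, so they contribute $O(\sigma^{-1/2})$. By orthonormality,
$$Q(0)=\frac{c_j}\sigma\int_0^{1/\sigma}\Big(\overline{W_j^-}\,W_j'-W_j\,\overline{W_j^-}{\,}'\Big)dy+O(\sigma^{-1/2}).$$
We have $W_j=e^{1/y}y^{iq-1/2}\omega_0$ and $\overline{W_j^-}=e^{-1/y}y^{-iq-1/2}\omega_0$. Hence the integrand equals $y^{-1}\dot U_+\omega_0^2$. By (3.6),
$$\dot U_+\omega_0^2=\partial_t\big(U_+\omega_0^2-\dot\omega_0^2\big).$$
The expression in parentheses vanishes at $t=-\infty$. By Lemma 3.3(iv), it tends to $4\nu^2c_+c_-\ne0$ as $t\to\infty$. Thus $|Q(0)|\ge c\,\sigma^{-1}$ for small $\sigma$, which contradicts (8.5). ∎

### 8.4. Energy growth and extremal Kerr

*Proof of Theorem 4.3.* Let $j$ be principal. Choose a smooth function $\zeta$ that equals $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$. For $\sigma\le\frac12$, set
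$$u=\zeta\Big(\frac{\log x}{\log\sigma}\Big)\,\sigma^{-1/2}W_j(x/\sigma)Z_j\in\mathcal X_+^{-1/2}.$$
Then $P_0(\sigma)u$ is supported in $\sigma^{2/3}\le x\le\sigma^{1/3}$, where it is $O(x^{-1/2}|\log\sigma|^{-1})$. By (6.1), $(P(\sigma)-P_0(\sigma))u$ is bounded, and it is supported in $x\le\sigma^{1/3}$. Hence
$$\|P(\sigma)u\|_{L^2}^2\le C|\log\sigma|^{-1}.$$
By (3.3), the data $\mathbf f=(\sigma-\mathcal A)(u,\sigma u)$ satisfy $E[\phi_{\mathbf f}](0)\le C|\log\sigma|^{-1}$.

Suppose that $\mathcal C(T)=o(\log T)$. Apply (8.1) to the observable $\partial_x\phi|_{\Sigma'_\tau}$:
$$\|\partial_xu\|_{L^2}\le C|\log\sigma|^{-1/2}\int_0^\infty e^{-\sigma\tau}\mathcal C(\tau)^{1/2}\,d\tau=o(\sigma^{-1}).$$
But the region $x\le\sigma$ alone gives $\|\partial_xu\|_{L^2}\ge c\,\sigma^{-1}$, a contradiction. ∎

*Proof of Corollary 4.4.* Normalize $M=a=1$. Use the co-rotating ingoing coordinates of [Gaj23], with $x=r-1$ and with $\tau$ equal to half the time function used there. Then $k=\partial_{\tilde\varphi}$ and, in the notation of that paper,
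$$q=m,\qquad\mu=\Lambda_{+,m\ell}-m^2,\qquad\nu^2=\Lambda_{+,m\ell}-2m^2+\tfrac14=\alpha_{m\ell}.$$
By [Gaj23, Lemma 2.1], $\alpha_{m|m|}<0$ for $|m|\ge2$, so this mode is principal.

Projection onto azimuthal number $m$ commutes with $P(\pm\sigma)$ and preserves the classes $\mathcal X_\pm^a$. We may therefore take the quasimodes to have azimuthal number $m$. The arguments of §§8.2–8.3, applied in $\mathcal D_m$ with $d=0$, show that each exceptional subspace is proper. By Lemma 8.1, each is meagre. The proof of Theorem 4.3 uses only data in $\mathcal D_m$. ∎
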